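\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\n}{\mathfrak n}
\newcommand{\nb}{\bar{\mathfrak n}}
\newcommand{\nh}{\widehat{\mathfrak n}}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\slh}[1]{\widehat{\mathfrak{sl}(#1)}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\pr}{pr}

\title{Alcoves, principal subspaces and Rogers--Selberg recursions
for all affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

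\begin{abstract}
Capparelli, Lepowsky and Milas derived the Rogers--Selberg recursions
from exact sequences of principal subspaces for $\slh2$. We extend
their sequences to every affine Lie algebra, twisted or untwisted, at
every level and for every highest weight. The terms are explicit
quotients of principal subspaces, indexed by alcoves. We deduce a
finite system of $q$--difference equations that determines the graded
dimensions of all principal subspaces, and a monomial basis for each of
them. We also prove the presentation conjectured by Sadowski, in all
untwisted types.
\end{abstract}

\section{Introduction}

Our starting point is the main theorem of Capparelli, Lepowsky and
Milas \cite{CLM}. Fix a level $k\ge1$, and let $W(j)$ be the principal
subspace, in the sense of Feigin and Stoyanovsky \cite{FS}, of the
standard $\slh2$--module of highest weight $(k-j)\Lambda_0+j\Lambda_1$.
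The theorem provides exact sequences
\begin{equation}\label{clm}
0\longrightarrow W(i)\longrightarrow W(k-i)\longrightarrow W(k-i+1)
\longrightarrow0\qquad(1\le i\le k),
\end{equation}
together with a bijection $W(0)\to W(k)$. The injections are lattice
translation operators, and the surjections in (\ref{clm}) are
coefficients of intertwining operators. For the normalized graded
dimensions this gives
\[
\chi_{k-i}(z,q)=\chi_{k-i+1}(z,q)+(zq)^i\chi_i(zq,q),\qquad
\chi_k(z,q)=\chi_0(zq,q).
\]
This is the Rogers--Selberg system. It is complete, in that it
determines every $\chi_j$, and it underlies the Gordon--Andrews
identities \cite{A}.

At level one, complete systems have since been obtained from exact
sequences in types $A$, $D$, $E$ \cite{CalLM2} and for basic modules of
twisted algebras (for instance \cite{CalLM3}, \cite{PS}). Less is known
at higher level. Calinescu \cite{C} and Sadowski \cite{S2} found
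sequences in type $A$ for certain weights supported on two nodes.
Calinescu, Penn and Sadowski \cite{CPS} found sequences for $A_2^{(2)}$
and noted that their recursions are not complete. For $\slh3$, Feigin,
Feigin, Jimbo, Miwa and Mukhin \cite{FFJMM} obtained a complete system
by enlarging the class of modules. Theirs is the closest precedent for
what we do.

Bases and presentations have also been studied directly. Quasi--particle
bases are known for vacuum modules and for rectangular highest weights
(see \cite{Ge}, \cite{BK1}, \cite{BS}, \cite{BK2}, \cite{T} and their
references). In type $A$, Ardonne, Kedem and Stone \cite{AKS} treated
characters for arbitrary highest weights by inverting a matrix of
Kostka polynomials. Sadowski \cite{S2} conjectured a presentation for
every highest weight in type $A$. Presentations of that form are known
for $\slh2$ \cite{FS}, \cite{CalLM1}, for $\slh3$ \cite{S1}, at level one
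in types $A$, $D$, $E$ \cite{CalLM2}, and for vacuum and rectangular
weights (see \cite{BK1}).

Here we remove all restrictions on the type, the level and the highest
weight. To each alcove $A$ we attach a module $W(A)$, and the principal
subspaces are among these modules. Our main result, Theorem \ref{main},
says that passing from $A$ to an adjacent alcove $A'$ in the dominant
direction either leaves the module unchanged or gives an exact sequence
\[
0\longrightarrow W(A+m\bar\gamma)\longrightarrow W(A)\longrightarrow
W(A')\longrightarrow0 .
\]
An explicit length condition decides between the two cases and supplies
the root $\gamma$ and the integer $m$. For $\slh2$ these are the
sequences (\ref{clm}). We obtain a complete finite system of recursions
(Corollary \ref{system}) and monomial bases (Corollary \ref{basis}).
Along the way we prove Sadowski's conjecture (Corollary \ref{pres}). We
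do not obtain multisums of Andrews' type for general weights.

We use Schubert varieties in place of intertwining operators. The
geometric view of principal subspaces goes back to \cite{FS}. The idea
of crossing one hyperplane at a time comes from the alcove model of
Lenart and Postnikov \cite{LP}, and Feigin and Makedonskyi \cite{FM} used
it to filter generalized Weyl modules.

\section{Principal subspaces}

Let $\gh$ be any affine Kac--Moody algebra, with Weyl group
$\mathcal W$. We follow \cite{K} for the numbering of the simple roots
$\alpha_0,\dots,\alpha_r$, the normalized form $(\cdot,\cdot)$, the null
root $\delta$ and the weight $\Lambda_0$. Let $\g$ be the simple
subalgebra with simple roots $\alpha_1,\dots,\alpha_r$. Write
$P=\bigoplus_i\Z\omega_i$ for its weight lattice, and put
$\rho=\sum_i\omega_i$ and $E=P\otimes\mathbb R$.

Every root has the form $\gamma=\bar\gamma+n\delta$ with
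$\bar\gamma\in P$. Let $\Gamma$ be the set of roots for which
$\bar\gamma$ is a positive multiple of a positive root of $\g$. The set
of real roots is $\Gamma\sqcup-\Gamma$. Choose real root vectors
$x_\gamma$, and put
\[
\nb=\bigoplus_{\gamma\in\Gamma}\mathbb Cx_\gamma,\qquad
\nb^i=\bigoplus_{\gamma\in\Gamma,\ \bar\gamma\in\Q\alpha_i}
\mathbb Cx_\gamma,\qquad \U=U(\nb).
\]
In the untwisted case $\nb=\n_+\otimes\mathbb C[t,t^{-1}]$, and we take
$x_{\beta+n\delta}=x_\beta(n)=x_\beta\otimes t^n$.

Fix an integer $k\ge1$. We identify $E$ with the set of real weights of
level $k$ modulo $\delta$, by $\nu\mapsto\hat\nu=k\Lambda_0+\nu$. For a
real root $\gamma$ and a weight $\mu$ of $\gh$ set
\[
a_\gamma(\mu)=-\langle\mu,\gamma^\vee\rangle,
\]
and abbreviate $a_\gamma(\hat\nu)$ to $a_\gamma(\nu)$. Then
$s_\gamma\nu=\nu+a_\gamma(\nu)\bar\gamma$. The function $a_\gamma$ is
integral on $P$. For $\gamma\in\Gamma$ it does not increase when a
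dominant vector is added to $\nu$.

If $\mu$ is $\mathcal W$--conjugate to a dominant integral weight
$\Lambda$, let $v_\mu$ be an extremal vector of weight $\mu$ in the
standard module $L(\Lambda)$. It is killed by the positive imaginary
root spaces and by $x_\gamma^b$ for $b>\max(0,a_\gamma(\mu))$. If
$m=a_\gamma(\mu)\ge0$, then $x_\gamma^mv_\mu$ is a nonzero multiple of
$v_{s_\gamma\mu}$. All this applies to $\mu=\hat\nu$ for every
$\nu\in P$. We write $v_\nu$ for $v_{\hat\nu}$ and define the
\emph{principal subspace}
\[
W(\nu)=\U v_\nu\cong\U/\Ann v_\nu\qquad(\nu\in P).
\]
When $\hat\nu$ is dominant, this is the usual principal subspace of
$L(\hat\nu)$.

We use two hyperplane arrangements in $E$. The hyperplanes $a_\gamma=0$
are the \emph{walls}, and they cut $E$ into \emph{chambers}. The group
$\mathcal W$ permutes the chambers simply transitively. Let $C_0$ be the
chamber on which $\hat\nu$ is dominant. The hyperplanes $a_\gamma=m$,
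$m\in\Z$, cut $E$ more finely into \emph{alcoves}, which are permuted by
the translations in $P$. Let $A_0$ be the alcove containing
$-\varepsilon\rho$ for small $\varepsilon>0$.

For a chamber $C$ set
\[
\ell(C)=\#\{\gamma\in\Gamma: a_\gamma|_{C_0}>0>a_\gamma|_C\}
-\#\{\gamma\in\Gamma: a_\gamma|_{C_0}<0<a_\gamma|_C\}.
\]
Call $\gamma\in\Gamma$ an \emph{edge} of $C$ if
$\ell(s_\gamma C)=\ell(C)+1$. These notions belong to Lusztig's generic
order \cite{Lu} and to the quantum Bruhat graph \cite{BFP}. By Lemma
\ref{edges} below, $C$ has finitely many edges, and $a_\gamma>0$ on $C$
for each of them.

Put $d_i=\max(1,(\alpha_i,\alpha_i)/2)$ and
$k_i=2d_ik/(\alpha_i,\alpha_i)\in\Z$. Let $c_i(\gamma)$ be the
coefficient of $\alpha_i$ in $\bar\gamma$. By the list of real roots in
\cite[Proposition 6.3]{K}, the map
$\gamma\mapsto\gamma-d_ic_i(\gamma)\delta$ permutes $\Gamma$. Moreover
\begin{equation}\label{shift}
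a_{\gamma-d_ic_i(\gamma)\delta}(\nu+k_i\omega_i)=a_\gamma(\nu).
\end{equation}
Hence translation by $k_i\omega_i$ permutes the chambers, changes $\ell$
by a constant, and takes edges to edges.

Now let $\nu\in E$ be any rational point. Choose $\nu_0\in P$ with
$\nu-\nu_0$ dominant, and define the left ideal
\begin{equation}\label{ideal}
I_\nu=\Ann v_{\nu_0}+\sum_{\gamma\in\Gamma}\
\sum_{b>\max(0,a_\gamma(\nu))}\U x_\gamma^b .
\end{equation}
For a chamber $C$ with $\nu\in\overline C$, let $S_{\nu,C}\subset I_\nu$
be the left ideal generated by
\[
x_\gamma\quad(\gamma\in\Gamma,\ a_\gamma|_C<0)\qquad\text{and}\qquad
x_\gamma^{\lfloor a_\gamma(\nu)\rfloor+1}\quad(\gamma\text{ an edge of }C).
\]
The following result is proved in Section 3. Part (a) plays the role of
\cite[Theorem 2.1]{CLM}.

\begin{theorem}\label{ideals}
The ideal $I_\nu$ does not depend on $\nu_0$. For every chamber $C$ with
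$\nu\in\overline C$,
\begin{itemize}
\item[(a)] $I_\nu=S_{\nu,C}+\Ann v_{\nu_0}$;
\item[(b)] $I_\nu=S_{\nu,C}+\sum_{i=1}^r\U\cdot\bigl(I_\nu\cap U(\nb^i)\bigr)$.
\end{itemize}
\end{theorem}

In particular $I_\nu=\Ann v_\nu$ for $\nu\in P$, and in general $I_\nu$
depends only on the integers $\lfloor a_\gamma(\nu)\rfloor$,
$\gamma\in\Gamma$. For an alcove $A$ we may therefore define
\[
I_A=I_\nu\quad(\nu\in A\text{ rational}),\qquad W(A)=\U/I_A .
\]
Each $W(A)$ is a quotient of a principal subspace, and
\begin{equation}\label{integral}
W(A_0+\nu)\cong W(\nu)\qquad(\nu\in P).
\end{equation}

\begin{corollary}\label{pres}
Let $\gh$ be untwisted, and let $\lambda\in P$ with $\hat\lambda$
dominant. Put $k_\beta=2k/(\beta,\beta)$. The left ideal
$\Ann v_\lambda$ is generated by the elements
\[
x_\beta(n)\ \ (n\ge0),\qquad
x_\beta(-1)^{k_\beta+1-\langle\lambda,\beta^\vee\rangle},
\]
for the positive roots $\beta$ of $\g$, together with the coefficients of
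the series $\bigl(\sum_{n\ge1}x_{\alpha_i}(-n)z^n\bigr)^{k_{\alpha_i}+1}$,
$1\le i\le r$.
\end{corollary}

\begin{proof}
For $\slh2$ this statement is the main theorem of \cite{CalLM1}. In
general the $x_{\pm\alpha_i}(n)$ generate a copy of $\slh2$, under which
$v_\lambda$ generates a standard module of level $k_{\alpha_i}$. So
$I_\lambda\cap U(\nb^i)$ is generated by the listed elements that belong
to $\alpha_i$. All the listed elements kill $v_\lambda$. By Lemma
\ref{edges}(a), the edges of $C_0$ are among the roots $\beta-\delta$,
and $a_{\beta-\delta}(\lambda)=k_\beta-\langle\lambda,\beta^\vee\rangle$.
Now apply Theorem \ref{ideals}(b) with $C=C_0$.
\end{proof}

In type $A$ this is the presentation conjectured in \cite[Section 3]{S2}.

\section{Demazure modules with rational weights}

Let $\nh$ be the sum of the positive root spaces of $\gh$, and let $R$ be
the graded dual of $U(\nh)$. It is a polynomial algebra. A root vector
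$x\in\nh$ acts on $R$ by the locally nilpotent derivation
$(\partial_xf)(u)=f(ux)$. For $f\ne0$ let $\deg_xf$ be the largest $b$
with $\partial_x^bf\ne0$. Since $R$ is a domain,
$\deg_x(f^d)=d\deg_xf$.

Let $w\in\mathcal W$, and write $|w|$ for its length. An
\emph{inversion} of $w$ is a positive root $\gamma$ with
$w^{-1}\gamma<0$. It is a \emph{cover} of $w$ if $|s_\gamma w|=|w|-1$.
We have a decomposition into subalgebras $\nh=\n(w)\oplus\mathfrak s(w)$,
where $\n(w)$ is spanned by the root vectors of the inversions and
$\mathfrak s(w)$ by the other positive root spaces. The elements of $R$
that vanish on $U(\nh)\mathfrak s(w)$ form the coordinate ring $R_w$ of
the Schubert cell $BwB/B$.

We need the following standard facts about the closure $X_w$ of this
cell; see \cite[Chapters VII and VIII]{Ku}.

\begin{itemize}
\item[(G1)] $X_w$ is a normal projective variety. The complement of the
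cell is the union of the prime divisors $X_{s_\gamma w}$, $\gamma$ a
cover. For $\lambda$ dominant integral there is a line bundle
$\mathcal L_\lambda$, ample if $\lambda$ is regular, with
$H^0(X_w,\mathcal L_\lambda)=(U(\nh)v_{w\lambda})^*$. The section
$\sigma_\lambda$ dual to $v_{w\lambda}$ has no zeros on the cell. For a
section $\phi$, the function $\phi/\sigma_\lambda\in R_w$ is
$u\mapsto\phi(uv_{w\lambda})$.

\item[(G2)] A reduced word $w=s_{i_1}\cdots s_{i_n}$ lists the
inversions as $\gamma_l=s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l}$ and gives
the Bott--Samelson resolution $Z\to X_w$. The complement of the cell in
$Z$ is a simple normal crossing divisor $Z_1+\dots+Z_n$. Here $Z_j$ is
the Bott--Samelson variety of the word with its $j$th letter omitted,
with boundary components $Z_l\cap Z_j$. If $\gamma_j$ is a cover, $Z_j$
is the strict transform of $X_{s_{\gamma_j}w}$. Bott--Samelson varieties
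have torsion--free Picard groups.

\item[(G3)] For any rational weight $\lambda$ put
$D_\lambda=\sum_la_{\gamma_l}(w\lambda)Z_l$. For $\lambda$ dominant
integral, $D_\lambda$ is the divisor of $\sigma_\lambda$ on $Z$. A
canonical divisor is $\mathcal K_Z=-\sum_lZ_l-D_{\varrho}$, where
$\langle\varrho,\alpha_i^\vee\rangle=1$ for $0\le i\le r$.
\end{itemize}

We also use the Kawamata--Viehweg theorem \cite[Section 9.1]{La}: if $M$
is a nef and big $\Q$--divisor with simple normal crossing support on a
smooth complex projective variety $Z$, then
$H^i(Z,\mathcal K_Z+\lceil M\rceil)=0$ for $i>0$. Vanishing theorems of
this kind are a familiar tool on Bott--Samelson varieties; compare
\cite{Ku} and \cite{AS}.

Let $\mu=w\lambda$, where $\lambda$ is dominant and $d\lambda$ is
integral for some integer $d\ge1$. Let $K_\mu\subset U(\nh)$ be the left
ideal generated by the positive imaginary root spaces and by the
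$x_\gamma^b$, for $\gamma$ positive real and $b>\max(0,a_\gamma(\mu))$.
Let $F(\mu)\subset R_w$ be the space of functionals vanishing on $K_\mu$.
Since $K_\mu$ is graded, it is the common kernel of the elements of
$F(\mu)$.

\begin{lemma}\label{four}
For $f\in R$ the following are equivalent.
\begin{itemize}
\item[(i)] $f\in F(\mu)$.
\item[(ii)] $f\in R_w$, and $f$ vanishes on $U(\n(s_\gamma w))x_\gamma^b$
for every cover $\gamma$ and every integer $b>a_\gamma(\mu)$.
\item[(iii)] There is a linear form $\phi$ on $L(d\lambda)$ with
$f^d(u)=\phi(uv_{d\mu})$ for all $u\in U(\nh)$.
\item[(iv)] $f\in R_w$ and $f\in H^0(Z,\lfloor D_\lambda\rfloor)$.
\end{itemize}
Moreover, for any $f\in R_w$ and any cover $\gamma$, the order of pole of
$f$ along $X_{s_\gamma w}$ is at most $\deg_{x_\gamma}f$.
\end{lemma}

\begin{proof}
Suppose that $f\in R_w$ has a pole of order $e>0$ along
$X_{s_\gamma w}$. A general point of this divisor is $gs_\gamma wB$ with
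$g\in\exp\n(s_\gamma w)$. Near it, $X_w$ is smooth and $f$ is a unit
times $h^{-e}$, where $h$ is a local equation of the divisor. The curve
$t\mapsto g\exp(tx_\gamma)wB$ lies in the cell and tends to that point as
$t\to\infty$. So the restriction of $f$ to the curve, which is the
polynomial
\[
\sum_{b\ge0}f(gx_\gamma^b)\,t^b/b!,
\]
has degree at least $e$. This proves the last assertion. It also shows
that $e\le a_\gamma(\mu)$ if (ii) holds. Since $\sigma_{d\lambda}$
vanishes to order $da_\gamma(\mu)$ along $X_{s_\gamma w}$, normality then
makes $f^d\sigma_{d\lambda}$ a regular section. By (G1), (ii) implies
(iii).

If (iii) holds, then $\deg_{x_\gamma}f^d\le d\max(0,a_\gamma(\mu))$ for
real $\gamma$, and $\deg_xf^d=0$ for imaginary root vectors $x$. Dividing
by $d$ gives (i). Clearly (i) implies (ii). Finally, for $f\in R_w$,
condition (iii) says that $d\operatorname{div}f+dD_\lambda\ge0$ on $Z$.
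This is (iv), because $\operatorname{div}f$ is integral.
\end{proof}

For $d=1$ the lemma gives $K_\mu=\Ann_{U(\nh)}v_\mu$. This is the
presentation of Demazure modules due to Joseph, Polo and Mathieu
\cite{M}; see \cite{KV} for other reductions of the relations. Taking
roots of sections, as in (iii), is an idea from standard monomial theory
\cite{Li}.

The next lemma will supply the injective maps in our sequences.

\begin{lemma}\label{colon}
Let $\gamma$ be a cover of $w$ such that $m=a_\gamma(\mu)$ is a positive
integer. Suppose that there is a rational weight $\kappa$ with
$a_\gamma(\kappa)=0$ and with $a_{\gamma'}(\kappa)>0$ for every inversion
$\gamma'\ne\gamma$ such that $a_{\gamma'}(\mu)\in\Z$. Then, for
$u\in U(\nh)$,
\[
ux_\gamma^m\in K_\mu\iff u\in K_{s_\gamma\mu}.
\]
\end{lemma}

\begin{proof}
Write $\partial=\partial_{x_\gamma}$. It suffices to show that
$\partial^mF(\mu)=F(s_\gamma\mu)$.

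Let $f\in F(\mu)$, and take $\phi$ as in Lemma \ref{four}(iii). Since
$\partial^{m+1}f=0$, the Leibniz rule shows that $(\partial^mf)^d$ is a
nonzero scalar times $\partial^{dm}(f^d)$. The latter is the functional
$u\mapsto\phi(ux_\gamma^{dm}v_{d\mu})$, and $x_\gamma^{dm}v_{d\mu}$ is a
multiple of $v_{ds_\gamma\mu}$. By Lemma \ref{four},
$\partial^mf\in F(s_\gamma\mu)$.

We prove surjectivity by counting dimensions. Let $\gamma=\gamma_j$, and
put $M=D_{\lambda+\varrho+\varepsilon w^{-1}\kappa}$ for a small rational
$\varepsilon>0$. The weight in the subscript is regular dominant, so $M$
is the pullback of an ample class on $X_w$. Hence $M$ is nef and big. The
hypothesis on $\kappa$ and (G3) give
\[
\mathcal K_Z+\lceil M\rceil=\lfloor D_\lambda\rfloor-Z_j .
\]
This divisor therefore has no $H^1$, and we get an exact sequence
\begin{equation}\label{restrict}
0\to H^0(Z,\lfloor D_\lambda\rfloor-Z_j)\to F(\mu)\to
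H^0\bigl(Z_j,\mathcal O(\lfloor D_\lambda\rfloor)|_{Z_j}\bigr)\to0 .
\end{equation}

Omitting the $j$th letter gives a reduced word for $s_\gamma w$. Its
inversions are $\gamma_l$ for $l<j$ and $s_\gamma\gamma_l$ for $l>j$. Let
$D'_\lambda$ be the corresponding divisor on $Z_j$. Its coefficient at
$Z_l\cap Z_j$ is $a_{\gamma_l}(\mu)-m\langle\gamma,\gamma_l^\vee\rangle$
for $l<j$, and $a_{\gamma_l}(\mu)$ for $l>j$. So the fractional part of
$D_\lambda$, which does not involve $Z_j$, restricts to the fractional
part of $D'_\lambda$. Also $dD_\lambda$ and $dD'_\lambda$ both represent
pullbacks of $\mathcal L_{d\lambda}$. Thus
$\mathcal O(\lfloor D_\lambda\rfloor)|_{Z_j}$ and
$\mathcal O(\lfloor D'_\lambda\rfloor)$ have isomorphic $d$th powers, and
by (G2) they are isomorphic. By Lemma \ref{four}, the last space in
(\ref{restrict}) has dimension $\dim F(s_\gamma\mu)$.

By the last assertion of Lemma \ref{four}, the kernel of $\partial^m$ on
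$F(\mu)$ lies in the first space of (\ref{restrict}). So $\partial^m$ has
rank at least $\dim F(s_\gamma\mu)$ on $F(\mu)$, as required.
\end{proof}

We now approximate $\nb$ by conjugates of $\nh$. For $N\ge0$ put
$C_N=C_0+N\sum_ik_i\omega_i$. Let $\nh_N$ be spanned by the positive
imaginary root spaces and by the $x_\gamma$ with $a_\gamma|_{C_N}<0$. It
is conjugate to $\nh$ under $\mathcal W$, so Lemmas \ref{four} and
\ref{colon} apply to it. We write $K_{\mu,N}$ and $F_N(\mu)$ for the
resulting spaces. Lengths, inversions and covers now refer to this
positive system. Its simple roots include
\[
\eta_i=\alpha_i-Nd_i\delta\quad(1\le i\le r),\qquad\text{with}\qquad
a_{\eta_i}(\nu)=Nk_i-\langle\nu,\alpha_i^\vee\rangle .
\]
We have a decomposition into subalgebras
$\nh_N=\nb_N\oplus\mathfrak t_N$, where $\nb_N=\nb\cap\nh_N$ and
$\mathfrak t_N$ is the sum of the remaining root spaces. The $\nb_N$
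increase with $N$, and their union is $\nb$.

Call a chamber $C$ \emph{$N$--low} if $a_{\eta_1},\dots,a_{\eta_r}$ are
positive on it. Every chamber is $N$--low for all large $N$. Let
$C=wC_N$ be $N$--low. Then a point of $C_N$ minus a point of $C$ is
dominant. It follows that all the inversions of $w$ lie in $\Gamma$, and
that
\begin{equation}\label{length}
|w|=\ell(C_N)-\ell(C).
\end{equation}
Part (b) of the next lemma is a case of the description of affine Bruhat
covers by Lam and Shimozono \cite{LS}. We include a proof that applies
to all affine types.

\begin{lemma}\label{edges}
\begin{itemize}
\item[(a)] If $\gamma$ is an edge of $C$, then $a_\gamma|_C>0$, and no
wall parallel to the wall of $\gamma$ lies strictly between that wall
and $C$. So distinct edges of $C$ have non--parallel walls.
\item[(b)] Let $C=wC_N$ be $N$--low. A cover $\gamma$ of $w$ is either
one of the $\eta_i$, or an edge of $C$ with
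$\n(s_\gamma w)\subset\nb_N$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Taking $N$ large in (\ref{length}), we see that for
$\gamma\in\Gamma$ and any chamber $C$,
\begin{equation}\label{up}
\ell(s_\gamma C)>\ell(C)\iff a_\gamma|_C>0 .
\end{equation}
This gives the first claim. Suppose that the wall of $\gamma'\in\Gamma$
is parallel to that of $\gamma$ and lies between it and $C$. The
translation $\tau=s_\gamma s_{\gamma'}$ preserves $\Gamma$, so it changes
$\ell$ by a constant. For a chamber $C'$ between the two walls,
(\ref{up}) gives $\ell(s_{\gamma'}C')<\ell(C')<\ell(s_\gamma C')$, so the
constant is positive. Then
$\ell(s_\gamma C)=\ell(\tau s_{\gamma'}C)>\ell(s_{\gamma'}C)>\ell(C)$,
and $\gamma$ is not an edge.

(b) Put $v=s_\gamma w$. If $s_\gamma C$ is $N$--low, then
$\n(v)\subset\nb_N$, and $\gamma$ is an edge by (\ref{length}).
Otherwise, for some $i$, the simple reflection $s=s_{\eta_i}$ satisfies
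$sv>v$, while $sw<w$. The lifting property of the Bruhat order gives
$v\le sw$. Since $|v|=|sw|$, we get $v=sw$ and $\gamma=\eta_i$.
\end{proof}

Let $\pr:U(\nh_N)\to U(\nb_N)$ be the projection along
$U(\nh_N)\mathfrak t_N$. It is a map of coalgebras and of left
$U(\nb_N)$--modules. Let $C=wC_N$ be $N$--low, let $\nu\in\overline C$ be
rational, and let $\mu=c\hat\nu$ with $c\ge1$ rational. Since
$\mathfrak t_N\subset\mathfrak s(w)\subset K_{\mu,N}$, we may set
\[
J_{\mu,N}=K_{\mu,N}\cap U(\nb_N)=\pr K_{\mu,N}.
\]
Let $\mathfrak m_i\subset\nh_N$ be the sum of the root spaces with
$\bar\gamma\in\Q\alpha_i$, the imaginary ones included.

\begin{lemma}\label{approx}
We have $J_{\mu,N}\subset J_{\mu,N'}$ for $N'\ge N$, and
\begin{equation}\label{bound}
J_{\mu,N}\subset S_{\nu,C}+\sum_{i=1}^r\U\cdot
\pr\Bigl(U(\mathfrak m_i)\,x_{\eta_i}^{\lfloor c\,a_{\eta_i}(\nu)\rfloor+1}\Bigr).
\end{equation}
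\end{lemma}

\begin{proof}
Let $f\in F_{N'}(\mu)$, with $\phi$ as in Lemma \ref{four}(iii). The
functional $g=f\circ\pr$ on $U(\nh_N)$ satisfies
$g^d(u)=\phi(\pr(u)v_{d\mu})=\phi(uv_{d\mu})$, because $\mathfrak t_N$
kills $v_{d\mu}$. So $g\in F_N(\mu)$, and $f$ vanishes on $J_{\mu,N}$.
This proves the first claim.

By the equivalence of (i) and (ii) in Lemma \ref{four},
\[
K_{\mu,N}=U(\nh_N)\mathfrak s(w)+\sum_{\gamma\text{ a cover}}\
\sum_{b>c\,a_\gamma(\nu)}U(\n(s_\gamma w))x_\gamma^b .
\]
Apply $\pr$. By the Poincar\'e--Birkhoff--Witt (PBW) theorem, the first
term maps onto $U(\nb_N)(\mathfrak s(w)\cap\nb)\subset S_{\nu,C}$. By
Lemma \ref{edges}(b) and since $c\ge1$, the terms with $\gamma$ different
from all $\eta_i$ already lie in $S_{\nu,C}$. The inversions of
$s_{\eta_i}w$ are images of inversions of $w$ under $s_{\eta_i}$, and
this reflection preserves
$\{\gamma\in\Gamma:\bar\gamma\notin\Q\alpha_i\}$. Hence
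$\n(s_{\eta_i}w)\subset\nb_N+\mathfrak m_i$. By PBW,
$U(\n(s_{\eta_i}w))\subset U(\nb_N)U(\mathfrak m_i)$, and (\ref{bound})
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ideals}]
Let $J_\nu$ be the increasing union of the $J_{\hat\nu,N}$ over large
$N$. It is a left ideal of $\U$, and it contains all the powers
$x_\gamma^b$ that occur in (\ref{ideal}). For $\nu\in P$ it equals
$\Ann v_\nu$, by Lemma \ref{four} with $d=1$. We claim that
\begin{equation}\label{compare}
J_\nu\subset S_{\nu,C}+J_{\nu'}\qquad\text{for every rational }\nu'\in E.
\end{equation}
Fix a large $N$. As $w$ has finitely many inversions, there is a rational
$c>1$ with $K_{c\hat\nu,N}=K_{\hat\nu,N}$. By Lemma \ref{approx},
$J_{\hat\nu,N}\subset J_{c\hat\nu,N'}$ for all $N'\ge N$. For large $N'$
we have
\[
c\,(N'k_i-\langle\nu,\alpha_i^\vee\rangle)\ge
N'k_i-\langle\nu',\alpha_i^\vee\rangle\qquad(1\le i\le r).
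\]
So the sum over $i$ in (\ref{bound}), taken at $N'$, lies in
$\U\cdot\pr K_{\hat\nu',N'}\subset J_{\nu'}$. This proves
(\ref{compare}).

Let $\nu-\nu_0$ be dominant, and choose a chamber $C'$ with
$\nu_0\in\overline{C'}$. Since $a_\gamma(\nu)\le a_\gamma(\nu_0)$ for
$\gamma\in\Gamma$, we have $S_{\nu_0,C'}\subset J_\nu$. By
(\ref{compare}) for the pair $(\nu_0,\nu)$, it follows that
$J_{\nu_0}\subset J_\nu$. Using (\ref{compare}) for $(\nu,\nu_0)$ as
well, we get
\[
I_\nu\subset J_\nu\subset S_{\nu,C}+J_{\nu_0}\subset I_\nu .
\]
This proves (a). It also proves that, independently of $\nu_0$,
\begin{equation}\label{union}
I_\nu=\bigcup_{N\gg0}\bigl(K_{\hat\nu,N}\cap U(\nb_N)\bigr),
\end{equation}
an increasing union. Part (b) follows from (\ref{bound}) with $c=1$,
because $\pr U(\mathfrak m_i)\subset U(\nb^i)$ by PBW.
\end{proof}

\section{The main theorem and consequences}

A \emph{step} $A\to A'$ is a pair of alcoves with a common facet, such
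that $\rho$ points from $A$ to $A'$ across the hyperplane $H$ of that
facet. Let $C$ be the chamber containing $A'$. The step is \emph{active},
with \emph{label} $(\gamma,m)$, if $C$ has an edge $\gamma$ such that
$a_\gamma$ takes a constant integer value $m$ on $H$. By Lemma
\ref{edges}(a), the label is unique and $m\ge1$.

\begin{theorem}\label{main}
Let $\gh$ be any affine Kac--Moody algebra, let $k\ge1$, and let
$A\to A'$ be a step. If the step is not active, then $W(A)=W(A')$. If it
is active with label $(\gamma,m)$, there is an exact sequence of
$\nb$--modules
\begin{equation}\label{seq}
0\longrightarrow W(A+m\bar\gamma)
\xrightarrow{\ u\,\mapsto\,ux_\gamma^m\ }W(A)
\xrightarrow{\ u\,\mapsto\,u\ }W(A')\longrightarrow0 .
\end{equation}
\end{theorem}

\begin{remark}\label{explicit}
Let $\gh$ be untwisted, and let $H$ be the hyperplane
$\langle\nu,\beta^\vee\rangle=c$, with $\beta>0$. Define integers $m,n$
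by $c+m=nk_\beta$ and $1\le m\le k_\beta$. The step is active exactly
when $\ell(A+m\beta)=\ell(A')+1$, where $\ell$ of an alcove is the value
of $\sum_{\alpha>0}\lfloor(\nu,\alpha)/k\rfloor$ on it. In that case
$x_\gamma=x_\beta(-n)$.

For $\slh2$, identify $P$ with $\Z$. Every alcove has the form $A_0+c$,
and every step is active. For $c=k-i$ the sequence (\ref{seq}) reads
\[
0\to W(k+i)\to W(k-i)\to W(k-i+1)\to0 .
\]
The translation operator of \cite{CLM} identifies $W(i)$ with $W(k+i)$.
Their intertwining map commutes with $\nb$ and takes generator to
generator, so it is our surjection up to a scalar. Thus we recover
(\ref{clm}).
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a rational point $p'\in A'$, and a rational point $p$ of the
common facet that lies on no hyperplane of the alcove arrangement other
than $H$. Both points lie in $\overline C$. Let $\gamma'\in\Gamma$. The
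value of $\lfloor a_{\gamma'}\rfloor$ at $p$ equals its value on $A$, so
$I_p=I_A$. Its value at $p'$ is the same unless $a_{\gamma'}$ is an
integer constant on $H$, in which case it is smaller by one.

Apply Theorem \ref{ideals}(a) to $p$ and $p'$, with the chamber $C$ and a
common $\nu_0$. If the step is not active, then $S_{p,C}$ and $S_{p',C}$
have the same generators, so $I_A=I_{A'}$. If it is active, the
generators differ only in that $x_\gamma^{m+1}$ is replaced by
$x_\gamma^m$. Hence
\[
I_{A'}=I_A+\U x_\gamma^m .
\]
Now $s_\gamma p=p+m\bar\gamma$ and $m\bar\gamma\in P$, so
$I_{s_\gamma p}=I_{A+m\bar\gamma}$. It remains to prove that, for
$u\in\U$,
\begin{equation}\label{last}
ux_\gamma^m\in I_p\iff u\in I_{s_\gamma p},
\end{equation}
since this says that the first map of (\ref{seq}) is well defined and
injective.

Take any $N$ such that $u\in U(\nb_N)$ and both $C=wC_N$ and
$s_\gamma C$ are $N$--low. By (\ref{length}), $\gamma$ is a cover of $w$.
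Let $\gamma'\ne\gamma$ be an inversion of $w$ with
$a_{\gamma'}(p)\in\Z$. Then $\gamma'\in\Gamma$ and
$a_{\gamma'}|_C>0$. By the choice of $p$, the wall of $\gamma'$ is
parallel to $H$. By Lemma \ref{edges}(a), it lies beyond the wall of
$\gamma$ as seen from $C$. So $a_{\gamma'}>0$ on the wall of $\gamma$.
Lemma \ref{colon} therefore applies to $\nh_N$, with $\mu=\hat p$ and
with $\kappa=\hat y$ for any rational point $y$ of the wall of $\gamma$.
It gives
\[
ux_\gamma^m\in K_{\hat p,N}\iff u\in K_{s_\gamma\hat p,N}.
\]
This holds for all large $N$, so (\ref{last}) follows from
(\ref{union}).
\end{proof}

We turn to graded dimensions. For $\gamma=\sum_{i\ge1}c_i\alpha_i+n\delta$
write $e^\gamma=z_1^{c_1}\cdots z_r^{c_r}q^{-n}$. In type $A_{2r}^{(2)}$
the exponents may be half--integers. Grade $W(A)$ by the root lattice of
$\gh$, with the generator in degree zero, and let $\chi_A$ be its graded
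dimension. We call the total degree in the $z_i$ the \emph{charge}.

By PBW, $W(A)$ is spanned by ordered monomials in those $x_\gamma$ for
which $a_\gamma|_A>0$. The $q$--degrees of these $x_\gamma$ are bounded
below, and the bound tends to infinity as $A$ moves off in the direction
$\rho$. So $\chi_A$ is a power series in the $z_i$, with constant term
$1$, whose coefficients are Laurent series in $q$. Moreover, if
$A^0\to A^1\to\cdots$ are the alcoves met by a generic ray of direction
$\rho$, then
\begin{equation}\label{limit}
\chi_{A^j}\longrightarrow1\quad\text{coefficientwise as }j\to\infty .
\end{equation}
Theorem \ref{main} gives $\chi_A=\chi_{A'}$ for a step that is not
active. For an active step it gives
\begin{equation}\label{rec}
\chi_A=\chi_{A'}+e^{m\gamma}\chi_{A+m\bar\gamma}.
\end{equation}
We also have
\begin{equation}\label{period}
\chi_{A+k_i\omega_i}=\chi_A\big|_{z_i\mapsto q^{d_i}z_i}.
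\end{equation}
Indeed, by (\ref{shift}) the two sides satisfy the same recursions in
$A$. If they differ for some $A$, take a monomial in $z_1,\dots,z_r$ of
least charge at which they differ for some alcove. Its coefficient in the
difference is unchanged by every step, so it is zero by (\ref{limit}), a
contradiction.

The auxiliary modules can be eliminated from these equations. For
$\nu\in P$ let $\chi(\nu)=\chi_{A_0+\nu}$. By (\ref{integral}), this is
the normalized graded dimension of the principal subspace $W(\nu)$. For
each $i$, follow a generic segment of direction $\omega_i$ to obtain
steps
\[
A_0=A^{i,0}\to A^{i,1}\to\dots\to A^{i,n_i}=A_0+\omega_i .
\]
As in \cite{LP}, we attach an operator to each step. For a function
$\psi$ on $P$ put $(T_{i,j}\psi)(\nu)=e^{m\gamma}\psi(\nu+m\bar\gamma)$
if the step $A^{i,j-1}+\nu\to A^{i,j}+\nu$ is active with label
$(\gamma,m)$. Otherwise put $(T_{i,j}\psi)(\nu)=0$.

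\begin{corollary}\label{system}
For $\nu\in P$ and $1\le i\le r$,
\begin{align}
\chi(\nu+\omega_i)&=\bigl((1-T_{i,n_i})\cdots(1-T_{i,1})\chi\bigr)(\nu),
\label{sys1}\\
\chi(\nu+k_i\omega_i)&=\chi(\nu)\big|_{z_i\mapsto q^{d_i}z_i}.
\label{sys2}
\end{align}
These equations amount to a finite system of linear $q$--difference
equations in $k_1\cdots k_r$ unknowns. The system has a unique solution
in power series in the $z_i$ with constant term $1$ and with Laurent
series in $q$ as coefficients.
\end{corollary}

\begin{proof}
Put $\psi_j(\nu)=\chi_{A^{i,j}+\nu}$. Then (\ref{rec}) says that
$\psi_j=(1-T_{i,j})\psi_{j-1}$, which gives (\ref{sys1}). Equation
(\ref{sys2}) is a case of (\ref{period}). By (\ref{shift}) and
(\ref{sys2}), it suffices to impose (\ref{sys1}) for one $\nu$ in each
class modulo $\bigoplus_i\Z k_i\omega_i$.

Suppose that two solutions differ. Let $z_1^{c_1}\cdots z_r^{c_r}$ be a
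monomial of least charge occurring in their difference for some $\nu$,
and let $b(\nu)$ be its coefficient. Some $c_i$ is nonzero. The $T_{i,j}$
raise the charge, so (\ref{sys1}) gives $b(\nu+\omega_i)=b(\nu)$. Then
(\ref{sys2}) gives $b(\nu)=q^{d_ic_i}b(\nu)$. Hence $b=0$, a
contradiction.
\end{proof}

\begin{example}
For $\slh3$ write $\chi_{a,b}=\chi(a\omega_1+b\omega_2)$. Let $0\le a<k$
and $0<b\le k$, and put $c=k-a-b$. The path in the direction $\omega_1$
has two steps. The first, for the root $\alpha_1$, is always active. The
second, for $\alpha_1+\alpha_2$, is active exactly when $c>0$. So
(\ref{sys1}) reads
\[
\chi_{a+1,b}=\chi_{a,b}-(z_1q)^{k-a}\chi_{2k-a,-c}
-(z_1z_2q)^{c}\bigl(\chi_{k-b,k-a}-(z_1q)^b\chi_{k+b,c}\bigr),
\]
where the term containing $(z_1z_2q)^c$ is omitted if $c\le0$. The
equations for $\omega_2$ follow by symmetry.
\end{example}

\begin{example}
For $A_2^{(2)}$ the set $\Gamma$ consists of the roots
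$\alpha_1+2n\delta$ and $\frac12\alpha_1+(n+\frac12)\delta$. In the
coordinate $u=\langle\nu,\alpha_1^\vee\rangle$, their walls lie at $k\Z$
and at $\frac k2+k\Z$ respectively. For $u\in\frac12\Z$ let $\chi_u$
belong to the alcove $(u-\frac12,u)$, and write $z=z_1$. Then
$\chi_{u+k}(z,q)=\chi_u(zq^2,q)$, and (\ref{rec}) becomes
\[
\chi_u-\chi_{u+1/2}=
\begin{cases}
(zq)^{k/2-u}\,\chi_{k-u},&0\le u<k/2,\\
(zq^2)^{k-u}\,\chi_{2k-u},&k/2\le u<k,\ u\in\Z,\\
0,&k/2\le u<k,\ u\notin\Z .
\end{cases}
\]
The integers $u$ with $0\le u\le k/2$ give the principal subspaces of
all the standard modules of level $k$. Unlike the system in \cite{CPS},
this one determines their graded dimensions.
\end{example}

Iterating Theorem \ref{main} solves the recursions. Fix steps
$A_0=A^0\to A^1\to\cdots$ along a generic ray of direction $\rho$, and
let $\nu\in P$. Call a finite, possibly empty, sequence
$1\le j_1\le\dots\le j_n$ \emph{admissible} for $\nu$ if the following
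holds. Starting from $\nu^{(0)}=\nu$, for $t=1,\dots,n$ in turn the step
\[
A^{j_t-1}+\nu^{(t-1)}\to A^{j_t}+\nu^{(t-1)}
\]
is active, with label $(\gamma_t,m_t)$ say, and we put
$\nu^{(t)}=\nu^{(t-1)}+m_t\bar\gamma_t$.

\begin{corollary}\label{basis}
The vectors $x_{\gamma_n}^{m_n}\cdots x_{\gamma_1}^{m_1}v_\nu$, indexed
by the sequences admissible for $\nu$, form a basis of $W(\nu)$. In
particular
\[
\chi(\nu)=\sum_{(j_1,\dots,j_n)\ \mathrm{admissible}}
e^{m_1\gamma_1+\dots+m_n\gamma_n}.
\]
\end{corollary}

\begin{proof}
We show, for all $\nu$ and all $h\ge0$, that the admissible sequences
whose entries exceed $h$ give a basis of $W(A^h+\nu)$. We use induction
on the charge. In charge zero only the empty sequence occurs.

The kernels of the surjections $W(A^h+\nu)\to W(A^j+\nu)$, $j\ge h$, form
an increasing filtration that starts at zero. By (\ref{limit}) it
exhausts each homogeneous component of positive charge. By Theorem
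\ref{main}, its $j$th quotient is zero unless $A^{j-1}+\nu\to A^j+\nu$ is
active. If that step has label $(\gamma,m)$, the quotient is a copy of
$W(A^{j-1}+\nu+m\bar\gamma)$ generated by the class of $x_\gamma^m$. By
induction, the relevant component of this copy has a basis indexed by
sequences that are admissible for $\nu+m\bar\gamma$ and have all entries
at least $j$. Prefixing $j$ to them gives exactly the sequences
admissible for $\nu$ with $j_1=j$.
\end{proof}

For $\slh2$ and $\nu=k-i$, these vectors are the monomials
$\cdots x_\alpha(-2)^{b_2}x_\alpha(-1)^{b_1}v_\nu$ with $b_1\le i$ and
$b_j+b_{j+1}\le k$. Admissibility thus extends Gordon's difference
conditions to every standard module of every affine Lie algebra.

\end{document}
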